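\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Billiards which are not infinitesimally rigid]
{Convex billiards which are not \\ infinitesimally rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct analytic strictly convex billiard tables, arbitrarily close to the disc, with a non-trivial deformation along which the length of every periodic orbit has zero first variation. We prove that no other table has a non-trivial variation which is the coboundary of a polynomial.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intr}

\subsection{Isospectral variations of a billiard table}
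By a \emph{table} we mean a bounded convex domain $\Omega\subset\mathbb C$ whose boundary $\Gamma$ is a $C^\infty$ curve of positive curvature. We orient $\Gamma$ counterclockwise and denote by $s$ the arc length, by $\tau$ the unit tangent and by $\nu=-i\tau$ the outer normal. A billiard trajectory comes to a point of $\Gamma$ with velocity $v_-$ and leaves it with velocity $v_+$, where
\begin{equation}
\label{reflection}
v_\pm=\tau e^{\pm i\theta},\qquad 0<\theta<\pi .
\end{equation}
Let the vertices $z_1,\dots,z_q$ of a periodic orbit move along a vector field $\xi$. Since $v_--v_+=2\nu\sin\theta$, the perimeter changes at the rate
\begin{equation}
\label{variation}
2\sum_{j=1}^q n(z_j)\sin\theta_j,\qquad n=\langle \xi,\nu\rangle .
\end{equation}

A smooth function $n$ on $\Gamma$ will be called an \emph{isospectral variation} if the sum (\ref{variation}) vanishes for every periodic orbit. The normal components of the infinitesimal motions $i\alpha z+\beta$, $\alpha\in\mathbb R$, $\beta\in\mathbb C$, have this property. They are the functions
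\begin{equation}
\label{trivial}
n=\Re\big((-\alpha z+i\beta)\bar\tau\big)
=\frac{d}{ds}\Big(-\frac{\alpha}{2}|z|^2+\Re (i\beta\bar z)\Big),
\end{equation}
and we call them \emph{trivial}. A table is \emph{infinitesimally rigid} if all its isospectral variations are trivial.

\medskip

Is every table infinitesimally rigid? Is this true at least near the disc? This is the linearized inverse problem for the length spectrum of a convex billiard. For closed surfaces of negative curvature the analogous question has a positive answer, due to V.~Guillemin and D.~Kazhdan \cite{GK}. For billiards the study of such sums over periodic orbits goes back to V.~Guillemin and R.~Melrose \cite{GM1}, \cite{GM2}, and it is the usual approach to P.~Sarnak's conjecture that smooth planar domains have no non-trivial isospectral deformations, see \cite{DKW}. We show that the answer to both questions is negative.

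\subsection{The disc and the case of axial symmetry}
For the disc the answer is well known.

\begin{thm}
\label{thm-disc}
The disc is infinitesimally rigid.
\end{thm}

Indeed, the vanishing of (\ref{variation}) on all regular $q$-gons, $q\ge2$, kills the Fourier coefficients of $n$ whose index is divisible by $q$. Only the indices $\pm1$ remain, and they correspond to translations.

The following much deeper result of J.~De Simoi, V.~Kaloshin and Q.~Wei is the main step in their proof of dynamical spectral rigidity of nearly circular tables within the axially symmetric class.

\begin{thm}[\cite{DKW}]
\label{thm-DKW}
Let a table be symmetric with respect to a line and sufficiently close to a disc in the $C^r$ topology, with $r$ large enough. Then every isospectral variation which is symmetric with respect to the same line is trivial.
\end{thm}

The case without symmetry is left open in \cite{DKW}. Related injectivity theorems, also for symmetric data, were proved for ellipses in \cite{GM1}, \cite{HZ} and for Liouville billiard tables in \cite{PT}. We know of no earlier example of a table which is not infinitesimally rigid.

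\subsection{Non-rigid tables and their moduli}
Our main result is as follows.

\begin{thm}
\label{thm-main}
There is a real-analytic family of tables $\Omega_{a,b}$ with analytic boundaries, where $a,b\in\mathbb C$ and $|a|+|b|\le 1/16$, such that $\Omega_{0,0}$ is the unit disc and no other table of the family is infinitesimally rigid. Up to similarity the family has three moduli, namely $|a|$, $|b|$ and $\Re(a^3\bar b^2)$. If $\Im(a^3\bar b^2)\ne0$ then $\Omega_{a,b}$ has no symmetries.
\end{thm}

The tables and their variations are explicit. The boundary of $\Omega_{a,b}$ is a closed trajectory of the equation $\dot z=i(z^3+az+b)^{1/3}$, and
$$
n=\frac{d}{ds}\Big(\frac34|z|^4+\frac12\Re(a\bar z^2)\Big).
$$
Geometrically, the argument of the normal is the mean of the arguments of the radii drawn from three foci, the roots of the cubic. With two foci the same rule defines an ellipse.

The reason for the vanishing of (\ref{variation}) is that $n\sin\theta$ is the coboundary of a cubic polynomial on the space of lines. In section \ref{sec-main} we prove that polynomials of higher degree give no further examples. We also prove that along our deformation the billiard maps are symplectically conjugate to first order, and that the first variations of all Dirichlet eigenvalues are cancelled by one harmonic potential.

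All these statements concern the first order. We do not construct a non-trivial family of tables with exactly the same spectrum, and Sarnak's conjecture is not disproved. What follows is that it cannot be proved by linearization alone, even for analytic tables near the disc.

\subsection{Tools}
The construction uses a classical fact: the highest Fourier coefficient of a polynomial integral of a two-dimensional geodesic flow is holomorphic, see \cite{Kol}, and \cite{Koz} for billiards. The Fourier expansion in the velocity is the one used in \cite{GK}. We prove everything that we need of it. The three propositions below are used only for the consequences in sections \ref{subsec-deformation} and \ref{subsec-Dirichlet}.

Parameterize $\Gamma$ by $x\in\mathbb R/\mathbb Z$. Let $\varrho\in(0,1/2]$ be a rational number with denominator $q$. Denote by $\ell(\varrho)$ the maximal perimeter of the inscribed $q$-gons given by sequences with $x_j\le x_{j+1}\le x_j+1$ and $x_{j+q}=x_j+q\varrho$. The function $\ell$ is the \emph{marked length spectrum} of the table.

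\begin{prop}[\cite{Bi}]
\label{prop-Birkhoff}
The maximum $\ell(\varrho)$ is attained at a periodic orbit.
\end{prop}

The next statement is Hadamard's formula, in the form which allows multiple eigenvalues. Here $f_\nu$ is the normal derivative of $f$.

\begin{prop}[see \cite{He} and \cite{Ka}, Chapter VII]
\label{prop-Hadamard}
Let $F^t$ be the flow of an analytic vector field with normal component $n$ on $\Gamma$, and let $V$ be a real-analytic function near $\overline\Omega$. The Dirichlet eigenvalues of $-\Delta+tV$ in $F^t(\Omega)$ which are equal to $\lambda$ at $t=0$ form analytic branches. Their derivatives at $t=0$ are the eigenvalues of the quadratic form
$$
f\mapsto\int_\Omega Vf^2-\int_\Gamma nf_\nu^2\,ds
$$
on the real $\lambda$-eigenspace of $-\Delta$, taken with the $L^2$ norm.
\end{prop}

We also use a version of the identity of F.~Rellich \cite{Re}.

\begin{prop}
\label{prop-Rellich}
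Let $f$ be a real solution of $\Delta f=-\lambda f$ in $\Omega$ which vanishes on $\Gamma$, and let $\eta$ be a holomorphic vector field near $\overline\Omega$. Then
$$
\int_\Gamma\langle\eta,\nu\rangle f_\nu^2\,ds=\lambda\int_\Omega(\operatorname{div}\eta)f^2 .
$$
\end{prop}

\begin{proof}
The left side is the flux of the field $2\langle\eta,\nabla f\rangle\nabla f+(\lambda f^2-|\nabla f|^2)\eta$. Its divergence is $2\langle D\eta\,\nabla f,\nabla f\rangle-(\operatorname{div}\eta)|\nabla f|^2+\lambda(\operatorname{div}\eta)f^2$. The first two terms cancel because $\eta$ is conformal.
\end{proof}

\subsection{Structure of the paper}
In section \ref{sec-cohom} we replace the vanishing of (\ref{variation}) by a cohomological equation and write this equation out for polynomials. In degree $3$ it reduces to a single first order differential equation for the boundary. Its closed solutions are studied in section \ref{sec-focal}, where we prove that they exist and that, apart from circles, they are never algebraic. Section \ref{sec-main} contains the proof of Theorem \ref{thm-main}, the classification theorem, and the consequences for the billiard map and for the spectra.

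\section{The cohomological equation}
\label{sec-cohom}

\subsection{Primitives of a variation}
The oriented line through $z$ with unit direction $v=e^{i\varphi}$ has coordinates $\varphi$ and $p=\Im(\bar zv)$. We write a function on the space of oriented lines as a function $u(z,v)$ which does not change when $z$ moves in the direction $v$:
\begin{equation}
\label{transport}
(v\partial+\bar v\bar\partial)u=0,\qquad \partial=\partial/\partial z,\quad \bar\partial=\partial/\partial\bar z .
\end{equation}

\begin{defn}
A real function $u$ on the space of oriented lines is a \emph{primitive} of a function $n$ on $\Gamma$ if, in the notation (\ref{reflection}),
\begin{equation}
\label{cohom}
u(z,v_+)-u(z,v_-)=2n(z)\sin\theta\qquad\text{for all } z\in\Gamma,\ 0<\theta<\pi .
\end{equation}
\end{defn}

\begin{lem}
\label{lem-telescope}
A smooth function which has a primitive is an isospectral variation.
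\end{lem}

\begin{proof}
The line which leaves a vertex of a periodic orbit is the line which comes to the next vertex. Hence the left sides of (\ref{cohom}) add up to zero.
\end{proof}

Replacing $\theta$ by $\pi-\theta$ in (\ref{cohom}) we see that $-u(z,-v)$ is a primitive of $n$ whenever $u(z,v)$ is. Taking the half-sum, we may always assume that the primitive is \emph{odd}: $u(z,-v)=-u(z,v)$.

\subsection{Polynomials on the space of lines}
By a \emph{polynomial} on the space of lines we mean a real polynomial in $p,\cos\varphi,\sin\varphi$. This notion does not depend on the origin. A polynomial is written uniquely as a finite sum
$$
u=\sum_{j\ge0,\ m\in\mathbb Z}c_{j,m}\,p^jv^m,\qquad c_{j,-m}=\overline{c_{j,m}} .
$$
Its \emph{degree} is the largest $j+|m|$ with $c_{j,m}\ne0$. It is odd if and only if $j+m$ is odd in all its terms.

\begin{lem}
\label{lem-Fourier}
A non-zero odd polynomial of degree $d$ has the form
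$$
u=\sum_{k=1,3,\dots,d}\Im\big(U_k\bar v^k\big),
$$
where $U_k$ are polynomials in $z,\bar z$, and the following holds.

\smallskip
\noindent {\rm (a)} $U_d=P(z)$ is a non-zero polynomial in $z$ of degree at most $d$, and its coefficient of $z^d$ is real.

\smallskip
\noindent {\rm (b)} If $d\ge3$ then $U_{d-2}=Q(z)-\bar zP'(z)$ for some polynomial $Q$.

\smallskip
\noindent {\rm (c)} For any point $z$, any unit vector $\tau$ and any $\theta$,
\begin{equation}
\label{jump}
u(z,\tau e^{i\theta})-u(z,\tau e^{-i\theta})=-2\sum_k\Re\big(U_k\bar\tau^k\big)\sin k\theta .
\end{equation}
\end{lem}

\begin{proof}
Substitute $p=\frac i2(z\bar v-\bar zv)$ and collect the powers of $v$, using $v\bar v=1$. The coefficient of $\bar v^k$ is $U_k/2i$. In particular
$$
U_d=2i\sum_{j=0}^dc_{j,j-d}\,(iz/2)^j .
$$
This gives (a), because $c_{d,0}$ is real and $d$ is odd. The coefficient of $\bar v^{d-1}$ in (\ref{transport}) gives $\bar\partial U_{d-2}+\partial U_d=0$, which is (b). Statement (c) follows from $e^{-ik\theta}-e^{ik\theta}=-2i\sin k\theta$.
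\end{proof}

The functions $\sin k\theta$ are linearly independent. Therefore $u$ is a primitive of $n$ if and only if on $\Gamma$
\begin{equation}
\label{conditions}
n=-\Re(U_1\bar\tau),\qquad \Re\big(U_k\bar\tau^k\big)=0\quad\text{for } k=3,5,\dots,d .
\end{equation}

\subsection{The case of degree $3$}
In this case (\ref{conditions}) imposes only one condition on the curve. For $P(z)=z^3+az+b$ we set
\begin{equation}
\label{uP}
u_P=4p^3-2p\Re(a\bar v^2)+\Im(b\bar v^3)=\Im\big(P(z)\bar v^3-\bar zP'(z)\bar v\big).
\end{equation}
The two expressions agree by the identities
$$
4p^3=\Im(z^3\bar v^3)-3|z|^2\Im(z\bar v),\qquad -2p\Re(a\bar v^2)=\Im(az\bar v^3)-\Im(a\bar z\bar v).
$$
We also introduce a function and a vector field on the plane:
\begin{equation}
\label{xi}
W=\frac34|z|^4+\frac12\Re(a\bar z^2),\qquad \xi=-i\nabla W=-i\bar zP'(z).
\end{equation}
On the boundary of any table put
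\begin{equation}
\label{nP}
n_P=\langle\xi,\nu\rangle=\Re\big(\bar zP'(z)\bar\tau\big)=dW/ds .
\end{equation}
Then (\ref{jump}) becomes
\begin{equation}
\label{key}
u_P(z,v_+)-u_P(z,v_-)=2n_P\sin\theta-2\Re\big(P\bar\tau^3\big)\sin3\theta .
\end{equation}

\section{Focal polynomials and trifocal tables}
\label{sec-focal}

\subsection{Focal polynomials}

\begin{defn}
Let $d$ be odd. A non-zero polynomial $P(z)$ of degree at most $d$, with real coefficient of $z^d$, is a \emph{focal polynomial of order $d$} of a table if $\Re(P\bar\tau^d)=0$ on $\Gamma$, or equivalently if $P\bar\nu^d$ is real on $\Gamma$. A table is \emph{trifocal} if it has a focal polynomial of order $3$.
\end{defn}

\begin{lem}
\label{lem-zeros}
A focal polynomial of order $d$ has degree exactly $d$, all its zeros lie inside $\Gamma$, and it is unique up to a real factor. If it exists then $\Gamma$ is analytic.
\end{lem}

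\begin{proof}
On each arc of $\Gamma$ without zeros of $P$, the function $\arg P-d\cdot\arg\nu$ is constant. So the increments of $\arg P$ over these arcs add up to $2\pi d$. A factor $z-z_0$ of $P$ contributes $2\pi$, $\pi$ or $0$ to this sum, according as $z_0$ lies inside, on or outside $\Gamma$. There are at most $d$ factors, and the first two claims follow.

Two focal polynomials of order $d$ have a non-trivial real linear combination of degree less than $d$. By the first claim it is zero. Finally, for a local branch of the root, $\tau/P^{1/d}$ has constant argument. Hence $\Gamma$ is locally an integral curve of a non-vanishing analytic vector field.
\end{proof}

For a trifocal table we always place the origin at the centroid of the three zeros and normalize the focal polynomial to $P=z^3+az+b$. By convexity the origin lies in $\Omega$.

\subsection{Transcendence of the boundary}
The next proposition will give both the non-triviality of $n_P$ and the classification theorem. We write $P^*$ for the polynomial whose coefficients are conjugate to those of $P$.

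\begin{prop}
\label{prop-transcendence}
Let $P$ be a monic focal polynomial of odd order $d$. The following statements are equivalent:

\smallskip
\noindent {\rm (i)} $H(z,\bar z)=0$ on $\Gamma$ for some non-zero polynomial $H(z,w)$;

\noindent {\rm (ii)} $P=(z-z_0)^d$ for some $z_0$;

\noindent {\rm (iii)} $\Gamma$ is a circle.
\end{prop}

\begin{proof}
Clearly (iii) implies (i). If (ii) holds then $\arg\nu-\arg(z-z_0)$ is constant on $\Gamma$. It vanishes at a point farthest from $z_0$, so $\Gamma$ is a circle with centre $z_0$.

Assume (i). Since $\Gamma$ is analytic and connected, we may take $H$ irreducible. Let $X$ be the compact Riemann surface of the curve $H(z,w)=0$. An arc of $\Gamma$ lifts to $X$ by $w=\bar z$, so $z$ and $w$ are non-constant meromorphic functions on $X$. On this arc $dw/dz=\bar\tau/\tau$ and $P(z)\bar\tau^d+P^*(w)\tau^d=0$. By analytic continuation
\begin{equation}
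\label{differentials}
\frac{z'(t)^d}{P(z(t))}=-\frac{w'(t)^d}{P^*(w(t))}
\end{equation}
for any local coordinate $t$ on $X$.

Let $t=0$ be a pole of $z$, of order $k\ge1$. The left side of (\ref{differentials}) has leading term $(-k)^dt^{-d}$. If $w$ had a pole of order $l\ge1$ at this point, the right side would have leading term $-(-l)^dt^{-d}$, which has the opposite sign. Hence $w_0=w(0)$ is finite. Let $l\ge1$ be the order of the zero of $w-w_0$, and let $r\ge0$ be the multiplicity of $w_0$ as a zero of $P^*$. Comparing the orders in (\ref{differentials}) we get $-d=d(l-1)-rl$. Thus $r=d$, which is (ii).
\end{proof}

\subsection{Construction of trifocal tables}
\label{subsec-construction}
Let $|a|+|b|\le1/16$ and $P=z^3+az+b$. In the region $|z|\ge1/2$ write
$$
P=z^3(1+\varepsilon),\qquad \varepsilon=az^{-2}+bz^{-3},\qquad |\varepsilon|\le\frac1{8|z|^2}\le\frac12 .
$$
Using the principal branch, set
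$$
Y(z)=z(1+\varepsilon)^{1/3},\qquad
\zeta(z)=z\exp\int_\infty^z\big((1+\varepsilon(y))^{-1/3}-1\big)\frac{dy}y .
$$
The integrand is $O(y^{-3})$, so $\zeta$ is single-valued. We have $Y^3=P$, $\zeta'/\zeta=1/Y$ and
\begin{equation}
\label{zeta}
\zeta=z+\frac a{6z}+\frac b{9z^2}+O(z^{-3}).
\end{equation}

\begin{prop}
\label{prop-existence}
The set $\{|z|\ge1/2,\ |\zeta(z)|=1\}$ bounds a trifocal table $\Omega_{a,b}$ with focal polynomial $P$. This table depends real-analytically on $(a,b)$, and $\Omega_{0,0}$ is the unit disc.
\end{prop}

\begin{proof}
Let $G=\log|\zeta|$. Since $|(1+\varepsilon)^{-1/3}-1|\le|\varepsilon|$ for $|\varepsilon|\le1/2$, integration along a ray gives
$$
\big|G-\log|z|\big|\le\frac1{16|z|^2}\le\frac14 .
$$
So $G<0$ on the circle $|z|=1/2$, and $G\to+\infty$ at infinity. The derivative of $G$ with respect to $\log|z|$ along a ray is $\Re(1+\varepsilon)^{-1/3}>0$. Hence every ray meets the set $G=0$ exactly once and transversally. This set is therefore an analytic Jordan curve, which depends analytically on $(a,b)$ and is the unit circle if $a=b=0$.

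The gradient of $G$ is $1/\overline Y$. Thus $\nu=Y/|Y|$, and $P\bar\nu^3$ is real. The curvature is
$$
\frac{d}{ds}\arg Y=\Im\frac{i\nu Y'}{Y}=\frac{\Re Y'}{|Y|},\qquad
Y'=\Big(1+\frac a{3z^2}\Big)(1+\varepsilon)^{-2/3}.
$$
The argument of each of the two factors of $Y'$ is at most $\pi/6$ in absolute value. So the curvature is positive.
\end{proof}

\begin{prop}
\label{prop-moduli}
Two tables $\Omega_{a,b}$ are similar if and only if they have the same values of $|a|$, $|b|$ and $\Re(a^3\bar b^2)$. If $\Im(a^3\bar b^2)\ne0$ then the identity is the only isometry preserving $\Omega_{a,b}$.
\end{prop}

\begin{proof}
The function $\zeta$ maps the exterior of $\Omega_{a,b}$ in the Riemann sphere properly to the exterior of the unit disc. It has one simple pole, so it is a conformal isomorphism. Such an isomorphism fixing $\infty$ is unique up to a factor of modulus $1$. By (\ref{zeta}), a map $z\mapsto\alpha z+\beta$ can send $\Omega_{a,b}$ to $\Omega_{\tilde a,\tilde b}$ only if
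$$
|\alpha|=1,\qquad\beta=0,\qquad\tilde a=\alpha^2a,\qquad\tilde b=\alpha^3b .
$$
By the construction these conditions are also sufficient, and complex conjugation sends $\Omega_{a,b}$ to $\Omega_{\bar a,\bar b}$. The three numbers in the statement separate the orbits of the resulting action of $O(2)$ on pairs $(a,b)$.

If $ab\ne0$, a rotation preserving the table has $\alpha^2=\alpha^3=1$, so it is the identity. A reflection preserving the table gives $a=\alpha^2\bar a$ and $b=\alpha^3\bar b$, and then $a^3\bar b^2$ is real.
\end{proof}

\section{Theorems on non-rigid tables}
\label{sec-main}

\subsection{Failure of infinitesimal rigidity}

\begin{thm}
\label{thm-A}
Let $\Omega$ be a trifocal table with focal polynomial $P=z^3+az+b$, where $(a,b)\ne(0,0)$. Then $n_P$ is a non-trivial isospectral variation of $\Omega$, with primitive $u_P$.
\end{thm}

\begin{proof}
The last term of (\ref{key}) vanishes on $\Gamma$. So $u_P$ is a primitive of $n_P$, and $n_P$ is isospectral by Lemma \ref{lem-telescope}. Suppose that $n_P$ is trivial. By (\ref{trivial}) and (\ref{nP}) the quartic polynomial $W$ then agrees on $\Gamma$ with a polynomial of degree at most $2$. By Proposition \ref{prop-transcendence} we get $P=(z-z_0)^3$. Since $P$ has no quadratic term, this means that $a=b=0$.
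\end{proof}

Theorem \ref{thm-main} follows from Theorem \ref{thm-A} and Propositions \ref{prop-existence} and \ref{prop-moduli}.

Two subfamilies show how the symmetry enters Theorem \ref{thm-DKW}. If $a$ and $b$ are real then the table is symmetric with respect to the real axis, and $n_P$ is antisymmetric. So it is not enough to assume that the table alone is symmetric. If $b=0$ then both the table and $n_P$ are invariant under $z\mapsto-z$. So the axial symmetry cannot be replaced by the central one.

\subsection{Polynomial primitives of arbitrary degree}
For $n=0$, a polynomial solution of (\ref{cohom}) is a polynomial first integral of the billiard. By the work of S.~Bolotin \cite{Bo}, M.~Bialy and A.~Mironov \cite{BM1} and A.~Glutsyuk \cite{Gl}, ellipses are the only tables with a non-constant one. The following theorem solves the corresponding inhomogeneous problem. Its proof does not use these results.

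\begin{thm}
\label{thm-B}
A table has a non-trivial variation with a polynomial primitive if and only if it is trifocal and is not a disc. In this case every variation with a polynomial primitive is the sum of a multiple of $n_P$ and a trivial variation.
\end{thm}

\begin{proof}
The ``if'' part follows from Proposition \ref{prop-transcendence} and Theorem \ref{thm-A}. Conversely, let a non-trivial $n$ have a polynomial primitive $u$. By Lemma \ref{lem-telescope} and Theorem \ref{thm-disc} the table is not a disc. We may assume that $u$ is odd, of degree $d$, and we use the notation of Lemma \ref{lem-Fourier}.

If $d=1$ then $n=-\Re(U_1\bar\tau)$ is of the form (\ref{trivial}), by Lemma \ref{lem-Fourier}(a). Hence $d\ge3$. By (\ref{conditions}), $P=U_d$ is a focal polynomial of order $d$. By Lemma \ref{lem-zeros} we can make it monic, dividing $u$ and $n$ by a real number.

\medskip

Let $d=3$. Then the table is trifocal, and $P$ is its only monic focal polynomial of order $3$. After the normalization of the origin, $u-u_P$ is an odd polynomial without third harmonic. So it is zero or has degree $1$. It is a primitive of $n-n_P$, which is therefore trivial.

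\medskip

It remains to exclude $d\ge5$. Put $U(z,w)=Q(z)-wP'(z)$, so that $U_{d-2}=U(z,\bar z)$. By (\ref{conditions}) the numbers $U_{d-2}\bar\tau^{d-2}$ and $\overline P\tau^d$ are purely imaginary on $\Gamma$. Hence
$$
U_{d-2}^{\,d}\,\overline P^{\,d-2}=\big(U_{d-2}\bar\tau^{d-2}\big)^d\big(\overline P\tau^d\big)^{d-2}
$$
is real. In other words, $H(z,\bar z)=0$ on $\Gamma$, where
$$
H(z,w)=\big(Q(z)-wP'(z)\big)^dP^*(w)^{d-2}-\big(Q^*(w)-z(P^*)'(w)\big)^dP(z)^{d-2}.
$$
Since $\Gamma$ is not a circle, Proposition \ref{prop-transcendence} shows that $H$ is the zero polynomial.

The first term of $H$ has degree $d(d-1)$ in $w$, with leading coefficient $-P'(z)^d$. So $Q^*(w)-z(P^*)'(w)$ has degree $d-1$ in $w$, and its leading coefficient is $c-d\cdot z$ for a constant $c$. We obtain
$$
P'(z)^d=(d\cdot z-c)^dP(z)^{d-2}.
$$
At a zero of $P$ of multiplicity $r$ this gives $d(r-1)=de+(d-2)r$ with $e\in\{0,1\}$, that is, $2r=d(1+e)$. As $d$ is odd, $e=1$ and $r=d$. By Proposition \ref{prop-transcendence} the curve $\Gamma$ is a circle, a contradiction.
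\end{proof}

\subsection{The marked length spectrum and the billiard map}
\label{subsec-deformation}
Let $\Omega$ be as in Theorem \ref{thm-A}, and let $F^t$ be the flow of the field $\xi$ in (\ref{xi}). For small $t$ the domain $\Omega_t=F^t(\Omega)$ is a table. Let $\ell_t$ be its marked length spectrum, and let $R_t$ be its billiard map, acting on the oriented lines which meet $\Omega_t$. Let $\Phi^t$ be the flow of the Hamiltonian vector field $Z$ defined by $\iota_Z(dp\wedge d\varphi)=du_P$.

\begin{thm}
\label{thm-C}
There are constants $C,c>0$ such that the following holds for all sufficiently small $t$.

\smallskip
\noindent {\rm (a)} $|\log\ell_t(\varrho)-\log\ell_0(\varrho)|\le Ct^2$ for all rational $\varrho\in(0,1/2]$.

\smallskip
\noindent {\rm (b)} $\Phi^{-t}\circ R_t\circ\Phi^t=R_0+O(t^2)$ on every compact set of lines which meet $\Omega$.

\smallskip
\noindent {\rm (c)} The Hausdorff distance from $\Omega_t$ to any table congruent to $\Omega$ is at least $c|t|$.
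\end{thm}

Statements (a) and (c) show that near $\Omega$ the recovery of a table from $\log\ell$, taken with the uniform norm, cannot be H\"older stable with an exponent greater than $1/2$.

\subsubsection{Proof of {\rm (a)}}
Take any periodic orbit of $\Omega_t$, of length $L$. Formula (\ref{variation}) for the dilation field gives $L=2\sum\langle z_j,\nu\rangle\sin\theta_j$. The origin is an interior point, so $\sum\sin\theta_j\le C_1L$ with $C_1$ independent of the orbit and of $t$. On $\partial\Omega_t$ we have $|\Re(P\bar\tau^3)|\le C_2|t|$. Summing (\ref{key}) over the orbit and using $|\sin3\theta|\le3\sin\theta$, we get
\begin{equation}
\label{rate}
\Big|2\sum_j\langle\xi(z_j),\nu\rangle\sin\theta_j\Big|\le6C_1C_2|t|L .
\end{equation}

Now $\ell_t(\varrho)$ is the maximal perimeter of the polygon with vertices $F^t(z_j)$, where $(z_j)$ runs over a fixed compact set of configurations on $\Gamma$. So it is a Lipschitz function of $t$. Let $t$ be a point where it is differentiable, and take a maximizing periodic orbit of $\Omega_t$ (Proposition \ref{prop-Birkhoff}). When the vertices of this orbit are moved by the flow, its perimeter is a smooth function of time which touches $\ell_t(\varrho)$ from below. Hence the two derivatives agree, and (\ref{rate}) gives $|\frac{d}{dt}\log\ell_t(\varrho)|\le6C_1C_2|t|$. It remains to integrate. \qed

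\subsubsection{Proof of {\rm (b)}}
We use the generating function of \cite{BM1}, \cite{BM2}. Let $h_t(\psi)=\langle z,\nu\rangle$ be the support function of $\Omega_t$, where $z$ is the boundary point with $\tau=e^{i\psi}$. Then $z=h_t\nu+h_t'\tau$. The lines through $z$ with directions $\varphi_\pm=\psi\pm\theta$ have $p_\pm=h_t\cos\theta\pm h_t'\sin\theta$. So the graph $\Lambda_t$ of $R_t$ is given by
$$
p_\pm=\pm\frac{\partial S_t}{\partial\varphi_\pm},\qquad S_t(\varphi_-,\varphi_+)=2h_t(\psi)\sin\theta .
$$
It is Lagrangian for the form $\omega=dp_+\wedge d\varphi_+-dp_-\wedge d\varphi_-$.

Let $A$ be the velocity of $\Lambda_t$ at $t=0$, with $\varphi_\pm$ kept fixed. Since $h_t=h_0+tn_P+O(t^2)$, the restriction of $\iota_A\omega$ to $\Lambda_0$ is $d(2n_P\sin\theta)$. For the field $B=(Z,Z)$ we have $\iota_B\omega=d\big(u_P(\varphi_+,p_+)-u_P(\varphi_-,p_-)\big)$. By (\ref{cohom}) these two forms agree on $\Lambda_0$. As $\Lambda_0$ is Lagrangian, $A-B$ is tangent to it. But $A-B$ is the velocity of the surface $(\Phi^{-t}\times\Phi^{-t})(\Lambda_t)$, which is the graph of $\Phi^{-t}\circ R_t\circ\Phi^t$. Hence the derivative of this map with respect to $t$ vanishes at $t=0$. \qed

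\subsubsection{Proof of {\rm (c)}}
The Hausdorff distance between convex domains is the uniform distance between their support functions. If (c) fails, then along a sequence $t\to0$ there are isometries $g_t$ such that the support function of $g_t(\Omega)$ is $h_0+tn_P+o(t)$. Pass to a subsequence and compose $g_t$ with a symmetry of $\Omega$, so that $g_t=\exp\eta_t$ for infinitesimal motions $\eta_t\to0$. Then
$$
\langle\eta_t,\nu\rangle+O(|\eta_t|^2)=tn_P+o(t).
$$
The linear map $\eta\mapsto\langle\eta,\nu\rangle$ is injective on infinitesimal motions, because $\Gamma$ is not a circle. Hence $\eta_t=O(t)$, and a limit point of $\eta_t/t$ has normal component $n_P$. This contradicts Theorem \ref{thm-A}. \qed

\subsection{The Dirichlet spectrum}
\label{subsec-Dirichlet}
The polynomial $u_P$ corresponds to a third order differential operator which commutes with the Laplacian. This leads to the following counterpart of Theorem \ref{thm-A}.

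\begin{thm}
\label{thm-D}
Let $\Omega$ be as in Theorem \ref{thm-A}. There is a function $V$, harmonic near $\overline\Omega$, such that every real Dirichlet eigenfunction $f$ of $\Omega$ satisfies
\begin{equation}
\label{Dirichlet}
\int_\Gamma n_Pf_\nu^2\,ds=\int_\Omega Vf^2 .
\end{equation}
Consequently all Dirichlet eigenvalues of $-\Delta+tV$ in $\Omega_t$ have zero derivative at $t=0$. The derivatives at $t=0$ of all branches of Dirichlet eigenvalues of $-\Delta$ in $\Omega_t$ are bounded by the single constant $\max_{\overline\Omega}|V|$.
\end{thm}

\begin{proof}
By Proposition \ref{prop-Hadamard} it suffices to prove (\ref{Dirichlet}). Let $\Delta f=-\lambda f$. The operators $\partial$ and $J=i(z\partial-\bar z\bar\partial)$ commute with $\Delta=4\partial\bar\partial$. So the real function
$$
g=-J^3f+2\Re\big(a\,\partial J\partial f+ib\,\partial^3f\big)
$$
also satisfies $\Delta g=-\lambda g$, and Green's formula gives
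\begin{equation}
\label{Green}
\int_\Gamma gf_\nu\,ds=0 .
\end{equation}
We compute $g$ on $\Gamma$. From $\partial\bar\partial f=-\lambda f/4$ we obtain
\begin{align*}
-J^3f&=2\Re\big(i(z^3\partial^3+3z^2\partial^2+z\partial)f\big)+\tfrac34\lambda|z|^2Jf,\\
\partial J\partial f&=i(z\partial^3+\partial^2)f+\tfrac i4\lambda\bar z\,\partial f .
\end{align*}
Therefore
\begin{equation}
\label{g}
g=2\Re(Df)-\tfrac\lambda2\Re(\xi\,\partial f),\qquad D=i\big(P\partial^3+P'\partial^2+\tfrac16P''\partial\big).
\end{equation}
On $\Gamma$ we have $\partial f=\bar\nu f_\nu/2$, so the second term of $g$ equals $-\lambda n_Pf_\nu/4$ there.

To find the first term, parameterize $\Gamma$ by $z(\sigma)$ with $\dot z=r\tau$. Here the dot stands for $d/d\sigma$, and $r$ is the real cube root of the non-vanishing real function $-iP\bar\tau^3$. Then $\dot z^3=-iP(z)$. Extend $z(\sigma)$ holomorphically, so that $\sigma=\sigma_1+i\sigma_2$ is a local conformal coordinate in which $\Gamma=\{\sigma_2=0\}$. With $k=\ddot z/\dot z$ we have
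\begin{gather*}
iP=-\dot z^3,\qquad iP'=-3k\dot z^2,\qquad iP''=-3(\dot k+2k^2)\dot z,\\
\dot z\partial=\partial_\sigma,\qquad \dot z^2\partial^2=\partial_\sigma^2-k\partial_\sigma,\qquad
\dot z^3\partial^3=\partial_\sigma^3-3k\partial_\sigma^2+(2k^2-\dot k)\partial_\sigma .
\end{gather*}
On substitution in (\ref{g}) the terms of order two cancel:
$$
D=-\partial_\sigma^3+\tfrac12\dot k\,\partial_\sigma .
$$
The function $f$ vanishes for $\sigma_2=0$ and satisfies $f_{\sigma_1\sigma_1}+f_{\sigma_2\sigma_2}=-\lambda|\dot z|^2f$. Hence $f_{\sigma_2\sigma_2}=0$ on $\Gamma$, and
$$
8\Re\partial_\sigma^3f=f_{\sigma_1\sigma_1\sigma_1}-3f_{\sigma_1\sigma_2\sigma_2}=0\quad\text{on }\Gamma .
$$
Moreover $\partial_\sigma f=\dot z\,\partial f=irf_\nu/2$ on $\Gamma$. We conclude that
$$
g\vert_\Gamma=-\tfrac14(\lambda n_P+m)f_\nu,\qquad m=2r\Im\dot k,
$$
where $m$ is an analytic function on $\Gamma$ which does not depend on $f$ or $\lambda$. By (\ref{Green}),
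\begin{equation}
\label{nm}
\lambda\int_\Gamma n_Pf_\nu^2\,ds=-\int_\Gamma mf_\nu^2\,ds .
\end{equation}

Finally, let $\chi$ be a conformal map of the unit disc onto $\Omega$. Let $K$ be holomorphic in the disc with $\Re K=-(m\circ\chi)/|\chi'|$ on the unit circle. Both functions extend across the circle, since $\Gamma$ and $m$ are analytic. The holomorphic vector field $\eta$ defined by $\eta(\chi(y))=y\chi'(y)K(y)$ has normal component $-m$ on $\Gamma$. Its divergence $V=2\Re\eta'$ is harmonic. Now (\ref{Dirichlet}) follows from (\ref{nm}) and Proposition \ref{prop-Rellich}, because $\lambda>0$.
\end{proof}

\end{document}
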